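\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\de}{\partial}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\overline{\mathbb{D}}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[H\"older regularity of envelopes]{H\"older regularity of envelopes and Markov's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the extremal function of a compact set in $\C^n$ is H\"older continuous if and only if the set satisfies Markov's inequality, solving a problem of Ple\'sniak, and we find the optimal modulus of continuity. We deduce a characterization of the compact sets whose envelopes are H\"older continuous, in any K\"ahler class.
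\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a nonempty compact subset of a compact K\"ahler manifold $(X^n,\omega)$, and let $v$ be a continuous function on $K$. We study the envelope
$$P_K(v)(x)=\sup\{u(x)\ |\ u\in PSH(X,\omega),\ u\leq v\text{ on }K\}.$$
When $K=X$ and $v$ is smooth, it belongs to $C^{1,1}(X)$. This is due to Berman \cite{Be} for rational classes, and to Tosatti \cite{To} and Chu-Zhou \cite{CZ} in general (see \cite{DT,DR} for later developments). When $K\neq X$ the obstacle is infinite off $K$. The envelope can then be unbounded or discontinuous, and even for a ball it is in general only Lipschitz. The regularity problem is now to decide for which sets it is H\"older continuous. This property governs, for instance, the known rates of equidistribution of Fekete points \cite{DMN}.

The classical case is $K\subset\C^n\subset\PP^n$, with $\omega=-\ddbar v$ on $\C^n$ and $v=-\frac12\log(1+|z|^2)$. Then $P_K(v)-v$ is the Siciak-Zaharjuta extremal function
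$$V_K(z)=\sup\{u(z)\ |\ u\in\mathcal{L},\ u\leq 0\text{ on }K\},$$
where $\mathcal{L}$ is the class of psh functions on $\C^n$ with $u\leq\log^+|z|+O(1)$. For $n=1$ it is the Green function with pole at infinity. If $V_K$ is H\"older continuous with exponent $1/m$, then Cauchy's estimate gives \emph{Markov's inequality with exponent $m\geq1$}: there is a constant $M$ such that
\begin{equation}\label{markov}
\|\nabla P\|_K\leq Md^m\|P\|_K
\end{equation}
for all $d\geq 1$ and all polynomials $P$ of degree at most $d$, where $\|\cdot\|_K$ is the sup norm on $K$. This is the usual way of proving \eqref{markov}, see e.g. \cite{PP}. The inequality is fundamental in polynomial approximation and in the extension of smooth functions \cite{Pl1,BM}.

A long-standing problem of Ple\'sniak asks whether the converse holds, and whether \eqref{markov} at least forces $K$ to be non-pluripolar and $V_K$ to be continuous (see \cite{Pl2,BB}). The converse was known for $m=1$ (see \cite{TT}) and for Cantor-type sets \cite{Bi1,Tot}. In one variable, Bia{\l}as-Cie\.z \cite{Bi2} proved that \eqref{markov} excludes polar sets, and with Eggink \cite{BE} she proved continuity of $V_K$ when $K\subset\mathbb{R}$, or when a local form of \eqref{markov} holds. As far as we know, the converse was open even for $n=1$, and non-pluripolarity was open for $n\geq2$. We answer these questions affirmatively:

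\begin{theorem}\label{main}
If a compact set $K\subset\C^n$ satisfies Markov's inequality with exponent $m$, then there is a constant $C$ such that
\begin{equation}\label{modulus}
|V_K(z)-V_K(z')|\leq C\,r^{1/m}|\log r|^{1-1/m}
\end{equation}
whenever $|z-z'|\leq r\leq\frac12$. Consequently, a compact set satisfies Markov's inequality for some exponent if and only if its extremal function is H\"older continuous, and in this case it is not pluripolar.
\end{theorem}

In particular, the infimum of the Markov exponents of $K$ is the reciprocal of the supremum of the H\"older exponents of $V_K$. The logarithm in \eqref{modulus} is absent for $m=1$. For $m>1$ it is needed, with exactly this power, as soon as $n\geq 2$:

\begin{theorem}\label{sharp}
For every $n\geq2$ and $m>1$ there is a compact set $K\subset\C^n$ which satisfies Markov's inequality with exponent $m$, and for which
$$\limsup_{r\to0}\frac{\sup\{V_K(z)\ |\ \dist(z,K)\leq r\}}{r^{1/m}|\log r|^{1-1/m}}>0.$$
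\end{theorem}

On the other hand, it can always be removed in one variable:

\begin{theorem}\label{plane}
If a compact set $K\subset\C$ satisfies \eqref{markov}, then
$$|V_K(z)-V_K(z')|\leq A\,(M|z-z'|)^{1/m}$$
for all $z,z'\in\C$, where $A$ depends only on $m$.
\end{theorem}

Baran and Bia{\l}as-Cie\.z \cite{BB} showed that H\"older continuity with exponent $1/m$ is equivalent to the family of inequalities
$$\|\de^\gamma P\|_K\leq C^{|\gamma|}d^{m|\gamma|}(|\gamma|!)^{1-m}\|P\|_K$$
for derivatives of all orders. So for $m>1$ the first order inequality implies these, with the same exponent, in dimension one and in no other dimension.

Returning to K\"ahler manifolds, write $B_R\subset\C^n$ for the ball of radius $R$ about $0$. Following \cite{BM,BE}, we say that $K\subset X$ is \emph{locally Markov} if each point of $K$ is the center of a chart, identified with $B_3$, in which
\begin{equation}\label{local}
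|\nabla P(x)|\leq M(d/r)^m\|P\|_{K\cap B(x,r)}
\end{equation}
for some constants $M,m\geq1$, all $x\in K\cap\ov{B_1}$, all $0<r\leq1$ and all polynomials $P$ of degree at most $d$.

\begin{theorem}\label{kahler}
For a nonempty compact subset $K$ of a compact K\"ahler manifold $(X,\omega)$, the following are equivalent:
\begin{itemize}
\item[(a)] $P_K(0)$ is H\"older continuous on $X$;
\item[(b)] $P_K(v)$ is H\"older continuous on $X$ for every H\"older continuous $v$;
\item[(c)] $K$ is locally Markov.
\end{itemize}
\end{theorem}

No rationality of $[\omega]$ is assumed. The relation between (a), (b) and local H\"older estimates for extremal functions was established by Nguyen \cite{Ng}. The new implication is that (c) gives the other two.

Theorem \ref{main} is proved in section \ref{sectmain}. The difficulty is that $V_K$ involves polynomials of all degrees, while at distance $r$ from $K$ the inequality \eqref{markov} only controls degrees up to $r^{-1/m}$. We lower the degree by taking approximate square roots of polynomials with the Ohsawa-Takegoshi theorem \cite{OT}, in the manner of Demailly's approximation theorem \cite{De}. Markov's inequality makes the loss at each step polynomial in the degree, and these losses can be summed. The example in Theorem \ref{sharp} is constructed in section \ref{sectsharp}, and Theorems \ref{plane} and \ref{kahler} are proved in sections \ref{sectplane} and \ref{sectkahler}.

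\section{H\"older regularity of extremal functions}\label{sectmain}

This section contains the proof of Theorem \ref{main}. We write $|\nabla P|=\max_{|\xi|=1}|\de_\xi P|$, and set
\[\begin{split}
\Phi_d(z)&=\sup\{|P(z)|\ |\ \deg P\leq d,\ \|P\|_K\leq1\},\\
\varpi(r)&=\sup\{V_K(z)\ |\ \dist(z,K)\leq r\}.
\end{split}\]
Since $\Phi_{d+d'}\geq\Phi_d\Phi_{d'}$, the Siciak-Zaharjuta theorem \cite[Theorem 5.1.7]{Kl} reads
\begin{equation}\label{sz}
V_K=\sup_d\frac1d\log\Phi_d=\lim_{d\to\infty}\frac1d\log\Phi_d.
\end{equation}
In particular we have the Bernstein-Walsh inequality $|P|\leq\|P\|_Ke^{dV_K}$ for $\deg P\leq d$. If $\varpi(r)\leq Br^{1/m}$ for $r\leq1$, then this and Cauchy's estimate on balls of radius $d^{-m}$ give \eqref{markov} with $M=e^B$. This is the classical half of the equivalence.

If $u$ is a competitor for $V_K$ and $|h|\leq r$, then so is $u(\cdot+h)-\varpi(r)$. Hence, as observed by B{\l}ocki (see \cite{Si}), if $\varpi(r)<\infty$ then $V_K$ is finite and
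\begin{equation}\label{blocki}
|V_K(z)-V_K(z')|\leq\varpi(r)\quad\text{for }|z-z'|\leq r.
\end{equation}
So it is enough to estimate $\varpi$. We will use the following standard form of the $L^2$ extension theorem, where $d\lambda$ is Lebesgue measure.

\begin{lemma}\label{ot}
Let $\vp$ be psh on $\C^n$, with $\vp(z_0)>-\infty$. Then there is an entire function $Q$ with $Q(z_0)=e^{\vp(z_0)}$ and
$$\int_{\C^n}\frac{|Q|^2e^{-2\vp}}{(1+|z-z_0|^2)^{n+1}}\,d\lambda\leq C_n,$$
where $C_n$ depends only on $n$.
\end{lemma}

\begin{proof}
We may assume that $z_0=0$. By \cite{OT} there is a holomorphic function $f$ on $B_1$ with $f(0)=e^{\vp(0)}$ and $\int_{B_1}|f|^2e^{-2\vp}d\lambda\leq C$. Fix a cutoff function $\chi$ supported in $B_1$ and equal to $1$ on $B_{1/2}$. The weight
$$\psi=2\vp+n\log|z|^2+\log(1+|z|^2)$$
is psh on $\C^n$, and $\ddbar\psi\geq\frac14\ddbar|z|^2$ on $B_1$. H\"ormander's theorem \cite{Ho} gives a solution of $\ov\de w=f\ov\de\chi$ with $\int|w|^2e^{-\psi}d\lambda\leq C$. The function $w$ is holomorphic near $0$, where $e^{-\psi}\geq c|z|^{-2n}$, so $w(0)=0$. Take $Q=\chi f-w$.
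\end{proof}

Assume now \eqref{markov}. Derivatives of $P$ are again polynomials of degree at most $d$, so $\|\de_\xi^jP\|_K\leq(Md^m)^j\|P\|_K$ for every unit vector $\xi$. Taylor's formula then gives
\begin{equation}\label{taylor}
\log\Phi_d(z)\leq Md^m\dist(z,K)\quad\text{for all }z\in\C^n.
\end{equation}
Let $\Omega=\{z\ |\ \dist(z,K)\leq1\}$. We claim that there is a constant $C$, independent of $d$, such that
\begin{equation}\label{key}
\Phi_{2d}\leq Cd^{2mn}\,\Phi_d^2\quad\text{on }\Omega.
\end{equation}

To see this, fix $z_0\in\Omega$ and a polynomial $P$ with $\deg P\leq2d$, $\|P\|_K\leq1$ and $P(z_0)\neq0$. Lemma \ref{ot} with $\vp=\frac12\log|P|$ gives an entire function $Q$ such that
\begin{equation}\label{root}
|Q(z_0)|^2=|P(z_0)|,\qquad\int_{\C^n}\frac{|Q|^2}{|P|\,(1+|z-z_0|^2)^{n+1}}\,d\lambda\leq C_n.
\end{equation}
Since $|P|=O((1+|z|^2)^d)$, the integral of $|Q|^2(1+|z|^2)^{-d-n-1}$ is finite. The homogeneous components of $Q$ are orthogonal on spheres about the origin, so those of degree at least $d+1$ vanish. Thus $Q$ is a polynomial of degree at most $d$.

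Let $x\in K$ and $s=(2d)^{-m}$. By \eqref{taylor} we have $|P|\leq e^M$ on $B(x,s)$, and on this ball $|z-z_0|$ is bounded in terms of the diameter of $K$. So the sub-mean value inequality and \eqref{root} give
$$|Q(x)|^2\leq Cs^{-2n}\int_{B(x,s)}|Q|^2d\lambda\leq Cd^{2mn}.$$
Therefore
$$|P(z_0)|=|Q(z_0)|^2\leq\|Q\|_K^2\,\Phi_d(z_0)^2\leq Cd^{2mn}\,\Phi_d(z_0)^2,$$
and \eqref{key} follows by taking the supremum over $P$.

We can rewrite \eqref{key} as
$$\frac1{2d}\log\Phi_{2d}\leq\frac1d\log\Phi_d+C\frac{\log(2d)}{d}.$$
We apply this in the degrees $d,2d,4d,\dots$ and sum. By \eqref{sz}, we obtain
\begin{equation}\label{rate}
0\leq V_K-\frac1d\log\Phi_d\leq C\frac{\log(2d)}{d}\quad\text{on }\Omega.
\end{equation}
Together with \eqref{taylor}, this shows that for every $d\geq1$ and $0<r\leq\frac12$,
$$\varpi(r)\leq Md^{m-1}r+C\frac{\log(2d)}{d}.$$
For $d=\lceil(|\log r|/r)^{1/m}\rceil$, both terms are at most $Cr^{1/m}|\log r|^{1-1/m}$. By \eqref{blocki} this proves \eqref{modulus}. Finally, the extremal function of a pluripolar set is infinite almost everywhere \cite[Chapter 5]{Kl}, so $K$ is not pluripolar. Theorem \ref{main} is proved.

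\begin{remark}
Suppose only that $\|\nabla P\|_K\leq M_d\|P\|_K$ for $\deg P\leq d$, with a nondecreasing sequence $M_d\geq1$. Taking $s=1/M_{2d}$ above gives $\Phi_{2d}\leq CM_{2d}^{2n}\Phi_d^2$ on $\Omega$, and so
$$\varpi(r)\leq\frac{M_dr}{d}+C\sum_{k\geq d}\frac{1+\log M_k}{k^2}.$$
Hence $V_K$ is continuous as soon as $\sum_k k^{-2}\log M_k<\infty$.
\end{remark}

\section{Optimality of the modulus}\label{sectsharp}

Here we prove Theorem \ref{sharp}. It is enough to treat $n=2$, since we can then take the product with a closed polydisc. We use coordinates $(x,y)$ on $\C^2$, and $\DD$ is the closed unit disc. Constants in this section depend only on $m>1$.

The set will be the bidisc, together with a sequence of thin cylinders which make $V_K$ large. Each cylinder is too thin for \eqref{markov} to hold in a certain range of degrees. We repair this by thickening it over small neighborhoods of roots of unity. Polynomials in that range of degrees cannot tell this from a thickening of the whole cylinder, while psh functions can.

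Let $q$ be a power of $2$, large enough that $\ve_q:=q^{1-m}\leq\frac14$, and let
$$Y_q=\{y\in\C\ |\ |y^q-1+\ve_q|\leq\ve_q\}.$$
This set lies in $\DD$ and contains the $q$-th roots of unity.

\begin{lemma}\label{lemy}
Let $p$ be a polynomial in one variable of degree at most $N$. Then $\|p'\|_{Y_q}\leq CN^m\|p\|_{Y_q}$. If $N\leq q/8$, then also $\|p\|_{\DD}\leq2\|p\|_{Y_q}$.
\end{lemma}

\begin{proof}
The extremal function of the lemniscate $Y_q$ is $\frac1q\log^+(|y^q-1+\ve_q|/\ve_q)$. At points within distance $r$ of $Y_q$ it is therefore at most
$$\frac1q\log\left(1+q^{m-1}(e^{qr}-1)\right).$$
If $r\leq1/q$, this is at most $\frac1q\log(1+2q^mr)\leq Cr^{1/m}$. If $1/q\leq r\leq1$, it is at most $r+(m-1)\frac{\log q}{q}\leq r+Cq^{-1/m}\leq Cr^{1/m}$. The first assertion follows, as recalled in section \ref{sectmain}.

Every point of the unit circle is within $\pi/q$ of a $q$-th root of unity. So Bernstein's inequality $\|p'\|_{\DD}\leq N\|p\|_{\DD}$ gives $\|p\|_{\DD}\leq\|p\|_{Y_q}+\frac{\pi N}{q}\|p\|_{\DD}$, which proves the second assertion.
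\end{proof}

Let $\kappa=(m-1)/4$. Given a sequence $d_j\to\infty$ of powers of $2$, put
$$t_j=\kappa\frac{\log d_j}{d_j},\qquad\xi_j=\exp(\sqrt{-1}\,2^{-j}),\qquad a_j=(1+t_j)\xi_j.$$
We take the $d_j$ so large that $\ve_{d_j}\leq\frac14$, $\log d_j\geq\max(2,1/\kappa)$ and
\begin{equation}\label{choice}
2d_j^{-m}\leq t_j\leq1-\cos(2^{-j-2}).
\end{equation}
For fixed $j$ we drop the index and write $d,t,\xi,a$. Let $q_*$ be the largest power of $2$ not exceeding $d\log d$. For each power $q$ of $2$ with $d\leq q\leq q_*$, let $D_q$ be the closed disc with center $a$ and radius
$$R_q=d^{-1}q^{1-m}\leq d^{-m}.$$
We define
$$K_j=(D_{q_*}\times\DD)\cup\bigcup_{d\leq q<q_*}(D_q\times Y_q),\qquad K=\DD^2\cup\bigcup_{j\geq1}K_j.$$
The sets $K_j$ accumulate only on $\{1\}\times\DD$, so $K$ is compact.

\begin{lemma}
The set $K$ satisfies Markov's inequality with exponent $m$.
\end{lemma}

\begin{proof}
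Let $\deg P\leq N$ and $\|P\|_K\leq1$. The bound $\|\de_yP\|_K\leq CN^m$ follows from Lemma \ref{lemy} and Bernstein's inequality. The latter also bounds $\de_xP$ on $\DD^2$. So let $(x,y)\in K_j$ and $p=P(\cdot,y)$. We have $|p|\leq1$ on $\DD$, and we must bound $p'(x)$.

Suppose first that $N\leq d$. Since $|x|\leq1+2t$, the Bernstein and Bernstein-Walsh inequalities give $|p'(x)|\leq Ne^{2tN}$. The function $\log(es)/s$ decreases for $s\geq1$, so $tN\leq\kappa\log(eN)$. Hence $|p'(x)|\leq N(eN)^{2\kappa}\leq CN^m$.

Suppose next that $N>d$. There is $q'\leq q_*$ such that $x\in D_{q'}$ and $D_{q'}\times\{y\}\subset K$. Let $q''$ be the power of $2$ with $8N\leq q''<16N$. If $q''<q'$, then Lemma \ref{lemy}, applied in the second variable, shows that $|P|\leq2$ on $D_{q''}\times\DD$, and $D_{q''}\supset D_{q'}$. If $q''\geq q'$, we just use $D_{q'}$. In both cases $|p|\leq2$ on a closed disc which contains $x$, has center $a$, and has radius $R$ with
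\begin{equation}\label{radius}
d^{-1}(16N)^{1-m}\leq R\leq d^{-m}.
\end{equation}
On the disc with center $a$ and radius $t$ we have $|p|\leq e^{2tN}$. Also $\log(t/R)\geq(m-1)\log d$, because $td\geq1$. So for $R\leq s\leq t$ the three circles theorem gives
$$\max_{|\zeta-a|\leq s}\log\frac{|p(\zeta)|}{2}\leq2tN\frac{\log(s/R)}{\log(t/R)}\leq\frac{N}{2d}\log\frac sR.$$
For $s=R(1+d/N)\leq2R\leq t$, the right hand side is at most $\frac12$. Cauchy's estimate and \eqref{radius} now give $|p'(x)|\leq4N/(dR)\leq CN^m$.
\end{proof}

It remains to bound $V_K$ from below. Fix a large $j$, let $\rho=R_{q_*}$, and define $\theta>0$ by $\theta\log(4/\rho)=\log(1+t/2)$. As $j\to\infty$ we have
\begin{equation}\label{sizes}
\rho\asymp d^{-m}(\log d)^{1-m},\qquad\theta\asymp d^{-1}\asymp\rho^{1/m}|\log\rho|^{1-1/m}.
\end{equation}
Consider the subharmonic functions
\[\begin{split}
g(x)&=\log\frac{|x+\xi|}{2}+\theta\log\frac{|x-a|}{4}=\log\frac{|x+\xi|}{|a+\xi|}+\theta\log\frac{|x-a|}{\rho},\\
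h(y)&=\frac{\theta}{\log d}\sum_{d\leq q<q_*}\log\frac{q_*}{q}\,\log\frac{|y^q-1+\ve_q|}{2},
\end{split}\]
where the sum runs over powers of $2$. The second expression for $g$ shows that
\begin{equation}\label{gnear}
\left|g(x)-\theta\log\frac{|x-a|}{\rho}\right|\leq|x-a|\quad\text{for }0<|x-a|\leq1.
\end{equation}

We claim that $u(x,y):=g(x)+h(y)-d^{-m}\leq0$ on $K$. Every term of $h$ is nonpositive on $\DD$. If $(x,y)\in K_i$ with $i\neq j$, then $|x-\xi_i|\leq2t_i$, and the angle between $\xi_i$ and $\xi_j$ is at least $2^{-i-1}$. So \eqref{choice} gives
$$|x+\xi_j|\leq2\cos(2^{-i-2})+2t_i\leq2.$$
The same bound holds for $x\in\DD$, and $|x-a|\leq4$ on all of $K$. Thus $u\leq0$ on $K\setminus K_j$. On $D_{q_*}\times\DD$ we have $g\leq\rho\leq d^{-m}$ by \eqref{gnear}. Lastly, on $D_q\times Y_q$ we have $g\leq\theta\log(R_q/\rho)+d^{-m}$, while keeping only the $q$-th term of $h$ gives
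$$h\leq\frac{\theta}{\log d}\log\frac{q_*}{q}\,\log\ve_q\leq-\theta(m-1)\log\frac{q_*}{q}=-\theta\log\frac{R_q}{\rho}.$$
This proves the claim.

Next, $u\leq\Lambda\log^+|(x,y)|+O(1)$, where
$$\Lambda=1+\theta+\frac{\theta}{\log d}\sum_{d\leq q<q_*}q\log\frac{q_*}{q}\leq1+\theta+C\frac{\theta q_*}{\log d}\leq C.$$
Therefore $V_K\geq u/\Lambda$. We evaluate at $x_0=a+3\rho$ and $y_0=\exp(2\pi\sqrt{-1}/3)$. This point is within $2\rho$ of $K$. For every power $q$ of $2$ we have $|y_0^q-1|=\sqrt3$, so $|y_0^q-1+\ve_q|\geq1$ and
$$h(y_0)\geq-\theta\frac{(\log\log d)^2}{\log d}.$$
By \eqref{gnear} we have $g(x_0)\geq\theta\log3-3\rho$. Since $d^{-m}=o(\theta)$ and $\log 3>1$, we get $u(x_0,y_0)\geq\theta$ for large $j$. Hence $\varpi(2\rho)\geq\theta/C$, and Theorem \ref{sharp} follows from \eqref{sizes}.

\section{Planar sets}\label{sectplane}

We now prove Theorem \ref{plane}. In one variable we can subtract part of the Riesz measure from a subharmonic weight. This compensates for the polynomial factor in Lemma \ref{ot}, and removes the logarithm. Let $\alpha=1/m$. The constants $c,C$ in this section depend only on $m$.

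By Theorem \ref{main} and \eqref{blocki}, the function $\varpi$ is finite, continuous and subadditive, and $\varpi(r)/r^{\alpha/2}\to0$ as $r\to0$. It is positive for $r>0$. Given $r_0>0$, let $\rho$ be a point where $\varpi(r)/r^{\alpha/2}$ attains its maximum on $(0,r_0]$. We will show that
\begin{equation}\label{goal}
\varpi(\rho)\leq A(M\rho)^\alpha.
\end{equation}
Then $\varpi(r_0)\leq(r_0/\rho)^{\alpha/2}\varpi(\rho)\leq A(Mr_0)^\alpha$, which by \eqref{blocki} proves the theorem.

Choose $z_0$ with $\dist(z_0,K)\leq\rho$ and $V_K(z_0)=\varpi(\rho)$, and rescale:
$$w(z)=\frac{V_K(z_0+\rho z)}{\varpi(\rho)},\qquad E=\frac{K-z_0}{\rho}.$$
The function $w$ is subharmonic and nonnegative, $w(0)=1$, and $w$ vanishes on $E$. The set $E$ contains a point $z_1$ with $|z_1|\leq1$. By \eqref{blocki} and the choice of $\rho$,
\begin{equation}\label{wmod}
|w(z)-w(z')|\leq|z-z'|^{\alpha/2}\quad\text{if }|z-z'|\leq1.
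\end{equation}
Let $\sigma=\frac1{2\pi}\Delta w$. Jensen's formula and \eqref{wmod} give
\begin{equation}\label{frost}
\sigma(B(z,s))\leq Cs^{\alpha/2}\quad\text{for all }z\in\C\text{ and }s\leq4.
\end{equation}

We claim that $b:=\sigma(B_3)\geq c>0$. On $B_3$ write $w=H-G$, where $G\geq0$ is the Green potential of $\sigma|_{B_3}$ and $H\geq w\geq0$ is harmonic. Since $H(0)\geq1$, Harnack's inequality gives $G(z_1)=H(z_1)\geq\frac12$. The Green function of $B_3$ with pole at $z_1$ is at most $\log(4/|\zeta-z_1|)$. So by \eqref{frost},
$$\frac12\leq\int_0^4\min(b,Cs^{\alpha/2})\frac{ds}{s},$$
and the claim follows.

The claim and \eqref{frost} imply that the potential
$$p(z)=\frac1b\int_{B_3}\log|z-\zeta|\,d\sigma(\zeta)$$
satisfies $|p(z)-\log(1+|z|)|\leq C$ on $\C$. Since $w-bp$ is subharmonic, so is $\vp=Aw-2p$ for any $A\geq2/c$. We apply Lemma \ref{ot} to $\vp$ at the origin. As $e^{4p}$ is comparable to $(1+|z|^2)^2$, we obtain an entire function $Q$ with
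$$|Q(0)|\geq C^{-1}e^A,\qquad\int_{\C}|Q|^2e^{-2Aw}d\lambda\leq C,$$
where $C$ does not depend on $A$. We have $w\leq\varpi(\rho)^{-1}\log^+|z|+O(1)$, so $Q$ is a polynomial of degree $d\leq A/\varpi(\rho)$.

By \eqref{wmod}, $w\leq\frac12$ within distance $2^{-2/\alpha}$ of $E$. The sub-mean value inequality then gives $\|Q\|_E\leq Ce^{A/2}$. We can therefore fix $A$, depending only on $m$, so that $|Q(0)|\geq e\|Q\|_E$. On the other hand, \eqref{taylor} applied to $Q((z-z_0)/\rho)$ gives
$$0<|Q(0)|\leq e^{Md^m\rho}\|Q\|_E.$$
Thus $1\leq Md^m\rho\leq M\rho\,(A/\varpi(\rho))^m$. This is \eqref{goal}, and Theorem \ref{plane} is proved.

\section{Envelopes in K\"ahler classes}\label{sectkahler}

Finally we deduce Theorem \ref{kahler} from Theorem \ref{main}. The strict positivity of $\omega$ lets us localize, as in \cite{Ng}.

\begin{lemma}\label{loc}
Let $E$ be a compact subset of a compact K\"ahler manifold $(Y,\eta)$, whose envelope satisfies $P_E(0)\leq C\dist(\cdot,E)^\alpha$ for some $0<\alpha\leq1$. Fix a chart $B_3\subset Y$. Then there is $C_0\geq1$ with the following property. Let $x\in E\cap\ov{B_1}$ and $0<r\leq1$, and let $w\leq1$ be a psh function on $B(x,1)$ with $w\leq0$ on $E\cap B(x,r)$. Then
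\begin{equation}\label{locest}
w(z)\leq C_0r^{-2}|z-x|^\alpha\quad\text{on }B(x,1).
\end{equation}
\end{lemma}

\begin{proof}
Choose $c>0$ with $\eta\geq c\ddbar|z|^2$ on $B_2$. The function
$$u=c\max\left(\frac{r^2}{4}w-|z-x|^2,\ -\frac12\right)$$
equals $-c/2$ near $\de B(x,1)$. Extended by this constant, it is $\eta$-psh on $Y$, and it is nonpositive on $E$. So $u\leq P_E(0)\leq C|z-x|^\alpha$ on $B(x,1)$, which gives \eqref{locest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kahler}]
Clearly (b) implies (a). Assume (a). Since $P_K(0)$ vanishes on $K$, Lemma \ref{loc} applies to $K\subset X$. Let $x\in K\cap\ov{B_1}$, and let $P$ have degree at most $d$, with $|P|\leq1$ on $K\cap B(x,r)$. Put
$$S=\max\Big(1,\ \sup_{B(x,1)}\tfrac1d\log|P|\Big).$$
Applying \eqref{locest} to $\frac{1}{Sd}\log|P|$ gives
$$\tfrac1d\log|P(z)|\leq C_0Sr^{-2}|z-x|^\alpha.$$
The right hand side is at most $S/2$ on $B(x,\delta)$, where $\delta^\alpha=r^2/(2C_0)$. The Bernstein-Walsh inequality for this ball gives $S\leq\max(1,S/2+\log(1/\delta))$, and so $S\leq C/r$. Hence $|P|\leq C$ on the ball with center $x$ and radius $(r^3/d)^{1/\alpha}$. Cauchy's estimate gives \eqref{local} with $m=3/\alpha$, which proves (c).

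Now assume (c), and fix a chart in which \eqref{local} holds. We view it as $B_3\subset\C^n\subset\PP^n$, and define compact sets
$$E=(K\cap\ov{B_1})\cup(\PP^n\setminus B_1),\qquad\hat E=\{Z\in\C^{n+1}\ |\ |Z|=1,\ [Z]\in E\}.$$
Note that $E\supset K\cap B_3$. We claim that $\hat E$ satisfies Markov's inequality. It is invariant under the circle action, so the homogeneous components of a polynomial $P$ are bounded on $\hat E$ by $\|P\|_{\hat E}$. It is therefore enough to prove that $\|\nabla H\|_{\hat E}\leq Cd^{2m}$ for $H$ homogeneous of degree $k\leq d$ with $\|H\|_{\hat E}\leq1$. Such an $H$ satisfies $|H(Z)|\leq|Z|^k$ on the cone over $E$. Let $Z\in\hat E$.

If $[Z]=[1:x]$ with $x\in K\cap\ov{B_1}$, then $p(z)=H(1,z)$ is bounded by $C|(1,x)|^k$ on $K\cap B(x,1/d)$. So \eqref{local} gives $|\nabla p(x)|\leq Cd^{2m}|(1,x)|^k$. Euler's identity and homogeneity then give $|\nabla H(Z)|\leq Cd^{2m}$.

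Otherwise $Z=(Z_0,Z')$ lies in the cone $\{|Z_0|\leq|Z'|\}$ over $\PP^n\setminus B_1$, whose boundary is smooth away from the origin. So $Z$ belongs to a closed ball of radius $c/d$ contained in this cone, with $c>0$ uniform. On this ball $|H|\leq C$, and the Bernstein-Walsh inequality for the ball and Cauchy's estimate give $|\nabla H(Z)|\leq Cd^2$. The claim is proved.

By Theorem \ref{main}, $V_{\hat E}$ is H\"older continuous with some exponent $0<\alpha<1$. Equip $\PP^n$ with the Fubini-Study form $\eta=\ddbar\log|Z|$. If $u$ is $\eta$-psh and $u\leq0$ on $E$, then $\log|Z|+u([Z])$ is a competitor for $V_{\hat E}$. Hence $P_E(0)\leq C\dist(\cdot,E)^\alpha$ on $\PP^n$, and Lemma \ref{loc} applies to $E$. For $x\in K\cap B_{1/2}$ and $r\leq\frac12$ we have $E\cap B(x,r)=K\cap B(x,r)$. For such $x$ and $r$, we conclude that \eqref{locest} holds for every psh function $w\leq1$ on $B(x,1)$ which is nonpositive on $K\cap B(x,r)$.

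It follows that $K$ is not pluripolar. Indeed, otherwise there is a psh function $\psi\leq0$ on $B(x,1)$, not identically $-\infty$, which equals $-\infty$ on $K\cap B(x,1)$. Then $w=1+\ve\psi$ violates \eqref{locest} at some point near $x$, when $\ve>0$ is small.

Let $v$ be H\"older continuous with exponent $0<\beta\leq1$. Since $K$ is not pluripolar, the functions $u\in PSH(X,\omega)$ with $u\leq v$ on $K$ are uniformly bounded above \cite{GZ}. Let $u$ be one of them, and write $\omega=\ddbar\phi$ on the chart. For suitable constants $C_1,C_2$, independent of $u,x,r$, we can apply \eqref{locest} to
$$w=C_1^{-1}\left(u+\phi-v(x)-\phi(x)-C_2r^\beta\right).$$
This gives
$$u(z)\leq v(x)+C\left(r^\beta+r^{-2}|z-x|^\alpha\right)\quad\text{on }B(x,1).$$
For $z\neq x$ we take $r=\frac12|z-x|^{\alpha/(2+\beta)}$, and obtain $u(z)\leq v(x)+C|z-x|^{\alpha\beta/(2+\beta)}$. Finitely many of the balls $B_{1/2}$ cover $K$, and $u$ is uniformly bounded above. So there are $C$ and $0<\gamma<1$, independent of $u$, such that
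$$u(z)\leq f(z):=\min_{x\in K}\big(v(x)+C\dist(z,x)^\gamma\big)\quad\text{for all }z\in X.$$
The function $f$ is H\"older continuous on $X$, and $f\leq v$ on $K$. Therefore $P_K(v)=P_X(f)$. By Lu-Phung-T\^o \cite[Section 4]{LPT}, the envelope $P_X(f)$ of a H\"older continuous function $f$ on $X$ is H\"older continuous. This proves (b).
\end{proof}

\end{document}
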